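\documentclass[oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbf E}
\newcommand{\Qbar}{{\overline{\mathbb Q}}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ar}{\mathrm{Ar}}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title[Large isogeny factors of Jacobians]{Large isogeny factors of Jacobians\\ over number fields}
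\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over a number field $k$. We show that if $A^n$ is an isogeny factor over $k$ of the Jacobian of a curve of genus $g$, then $n\dim A\leq(5/6+o(1))g$. Nothing is assumed about the complementary factor, the height of the curve, or its reduction. This is a number field counterpart of Xiao's bound for the fixed part of a family of Jacobians. We also show that only finitely many curves of given genus $g$ over fields of bounded degree have a Jacobian whose CM part has dimension greater than $(5g+1)/6$.
\end{abstract}

\subjclass[2020]{14H40, 11G10, 14G40, 14K22}
\maketitle

\section{Introduction}

Let $X$ be a curve of genus $g\geq2$ and let $A$ be an abelian variety, both defined over a number field $k$. By the \emph{$A$-part} of an abelian variety over $k$ we mean its largest abelian subvariety that is $k$-isogenous to an abelian subvariety of a power of $A$. Let $q_A(X)$ denote the dimension of the $A$-part of $\Jac(X)$.

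Fit\'e, Florit and Guitart \cite{FFG} proved that $38$ of the $92$ geometric endomorphism algebras of geometrically split abelian surfaces over $\Q$ are not attained by Jacobians over $\Q$. As the genus grows, Jacobians are expected to miss much more. Ekedahl and Serre \cite{ES93} asked whether the genus of a curve is bounded if its Jacobian is isogenous to a product of elliptic curves; this is open (see \cite{Auf26} for the largest known example). In the same spirit, one expects that a given abelian variety cannot account for a large proportion of a Jacobian of large dimension.

Over a finite field this follows from counting points \cite{EHR14}. For a non-isotrivial family of complex curves, Xiao \cite{Xia87} showed that the constant part of the Jacobian has dimension at most $(5g+1)/6$. Over number fields, Kukulies \cite{Kuk10} and Chen, Lu and Zuo \cite{CLZ17} bounded the genus in situations where the \emph{whole} Jacobian is isogenous to a power of an elliptic curve of controlled height. The height of $X$ is then bounded in advance, and this limits the bad reduction of $X$. As soon as one unknown factor is allowed, even an elliptic curve, that bound is lost. Our main result allows an arbitrary unknown factor of dimension almost $g/6$. We write $h$ for the stable Faltings height, normalized to be nonnegative.

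\begin{theorem}\label{theorem: main}
For every $a\geq1$ and $\varepsilon>0$ there is a constant $C$ with the following property. Let $k$ be a number field of degree $d$, let $A/k$ be an abelian variety of dimension at most $a$, and let $X/k$ be a curve of genus
$$
g\geq C\,d\,\bigl(h(A)+\log 2d\bigr).
$$
Then $q_A(X)<(5/6+\varepsilon)\,g$.
\end{theorem}

The theorem results from two bounds for the height that are incompatible in large genus. The first says that a repeated factor forces the height to be large.

\begin{theorem}\label{theorem: lower}
Let $X$ be a curve of genus $g\geq 2$ over a number field $k$ of degree $d$. If $A^n$ is a $k$-isogeny factor of $\Jac(X)$, where $1\leq\dim A\leq a$, then
$$
h(\Jac(X))+g\gg_a \frac{n^5}{d\,g^3}\,.
$$
\end{theorem}

When $n$ is proportional to $g$ this bound is quadratic in $g$, whereas the known bounds valid for all curves are linear (see \cite{Wil26}). The second says that a large known factor forces the height to be small.

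\begin{theorem}\label{theorem: upper}
Let $X$ be a curve of genus $g\geq 2$ and $A$ an abelian variety of dimension at most $a$, both over a number field of degree $d$.
\begin{enumerate}[i)]
\item If $q_A(X)>(5g+1)/6$, then $h(\Jac(X))\ll_{a,g}h(A)+\log 2d$.
\item If $q_A(X)\geq(5/6+\varepsilon)g$ and $g$ is large in terms of $a$ and $\varepsilon$, then
$$
h(\Jac(X))\ll_{a,\varepsilon}g\,\bigl(h(A)+\log gd\bigr).
$$
\end{enumerate}
\end{theorem}

Theorem \ref{theorem: lower} is proved in \S\ref{section: lower}. Each map $X\to A$ gives a nef adelic line bundle on $X$. When there are many such maps, some of these bundles have their curvature concentrated near a point, and the arithmetic Hodge index theorem turns this concentration into height.

Theorem \ref{theorem: upper} occupies the other sections. In \S\ref{section: slope} we carry Xiao's argument over to Arakelov theory. The resulting inequality has an error term with no geometric counterpart, which measures how the known factor is glued to its complement. The general isogeny estimates of \cite{GR14b,GR23} bound this term well enough for part $i)$, but their dependence on $g$ is too weak for part $ii)$. In \S\ref{section: periods} we adapt the proof of the period theorem of Gaudron and R\'emond \cite{GR14a} so that it uses many periods at once. In \S\ref{section: proofs} we apply this to the abelian subvariety generated by randomly chosen periods, and thereby find a large piece of the $A$-part that is only mildly glued to the rest of the Jacobian.

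For complex multiplication one obtains statements in which $A$ is not fixed.

\begin{corollary}\label{corollary: CM}
Fix $d\geq1$. Each of the following conditions is satisfied by only finitely many $\Qbar$-isomorphism classes of curves $X$ of genus $g\geq 2$ defined over number fields $k$ of degree at most $d$.
\begin{enumerate}[i)]
\item For fixed $g$: the variety $\Jac(X)_\Qbar$ has a CM abelian subvariety of dimension greater than $(5g+1)/6$.
\item For fixed $a$ and $\varepsilon>0$, and arbitrary $g$: there is a geometrically CM abelian variety $A/k$ of dimension at most $a$ with $q_A(X)>(5g+1)/6+\varepsilon g$.
\end{enumerate}
\end{corollary}

Both statements fail for abelian varieties, as products $E^n\times B$ show. Part $i)$ gives in particular Coleman's finiteness conjecture on endomorphism rings for these Jacobians. We do not settle the question of Ekedahl and Serre: Theorem \ref{theorem: main} concerns isogenies defined over $k$, and its bound depends on $A$. We also do not expect the constant $5/6$ to be optimal.

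\subsection*{Notation and terminology}
Curves are smooth, projective and geometrically connected. We write $J=\Jac(X)$ and fix an embedding $k\subset\C$. Arithmetic degrees and intersection numbers are divided by the degree of the base field. We put $h(B)=h_F(B)+\frac12\dim B\cdot\log(2\pi^2)$, where $h_F$ is the stable height in Faltings' normalization. Then $h\geq0$ by a theorem of Bost, $h$ is additive on products and invariant under duality, and an isogeny of degree $e$ changes $h$ by at most $\frac12\log e$.

A polarization $L$ of an abelian variety $U$ defines a hermitian norm on $\Lie U_\C$. The covolume of the period lattice for this norm is $\chi(U)=h^0(U,L)$. Abelian subvarieties carry the induced polarization. If $B\subseteq U$ has orthogonal complement $B'$, then
\begin{equation}\label{equation: chi}
\chi(B)\chi(B')=\#(B\cap B')\,\chi(U),\qquad \#(B\cap B')\leq\chi(B)^2.
\end{equation}
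For $U=J$ we write $B'=B^\perp$. In this case $\chi(B^\perp)=\chi(B)$, the quotient $J/B^\perp$ is dual to $B$, and
\begin{equation}\label{equation: heights}
|h(B)+h(B^\perp)-h(J)|\leq\log\chi(B).
\end{equation}

Let $\omega^2$ be the self-intersection of the Arakelov dualizing sheaf of $X$, computed over a field $K$ of semistable reduction, and let $\delta$ be Faltings' invariant. Dropping the nonnegative finite terms from the Noether formula \cite{Fal84,MB89} gives
\begin{equation}\label{equation: Noether}
\omega^2+\frac1{[K:\Q]}\sum_{\sigma\colon K\to\C}\delta(X_\sigma)\leq12\,h(J)+O(g).
\end{equation}

\section{The lower bound}\label{section: lower}

In this section we prove Theorem \ref{theorem: lower}. Implied constants depend only on $a$.

\subsection{Nef line bundles attached to maps}
Let $\iota\colon X\to J$ be the map $x\mapsto(2g-2)x-K_X$. For a symmetric line bundle $L$ on $J$, with its canonical adelic metric $\bar L$, put $L_X=(2g-2)^{-2}\iota^*\bar L$. We extend this notation to real linear combinations. If $L$ and $L'$ are nef, then $L_X\cdot L'_X\geq0$: this holds for ample classes by \cite{Zha95b}, and in general by continuity.

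Let $\Theta$ be the standard symmetric line bundle on $J$ that represents twice the principal polarization. Then $\Theta_X^2=\frac g{g-1}\,\omega_a^2$, where $\omega_a$ is Zhang's admissible dualizing sheaf, and $\omega_a^2\leq\omega^2$ (see \cite{Zha93} and \cite[\S1.4]{Yua21}). Wilms \cite{Wil17} proved that $\delta>-2g\log(2\pi^4)$. By \eqref{equation: Noether} we obtain
\begin{equation}\label{equation: Theta}
\Theta_X^2\ll h(J)+g.
\end{equation}

Fix a symmetric ample line bundle $L$ on $A$. Let $H=\Hom_k(J,A)\otimes\R$ and $N=\dim H\geq n$. The quadratic map $\varphi\mapsto\cM_\varphi=(\varphi^*L)_X$ extends to $H$. Write the invariant curvature form of $L$ as $\frac i2\sum_{r=1}^s\eta_r\wedge\bar\eta_r$, where $s=\dim A$. We identify invariant forms on $J_\C$ with holomorphic forms on $X(\C)$, normed by $\|\eta\|^2=\frac i2\int\eta\wedge\bar\eta$. The curvature and the degree of $\cM_\varphi$ are
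$$
\nu_\varphi=\frac i2\sum_r\varphi^*\eta_r\wedge\overline{\varphi^*\eta_r},\qquad
|\varphi|^2:=\sum_r\|\varphi^*\eta_r\|^2 .
$$
This makes $H$ a Euclidean space. Choose an orthonormal basis $\varphi_1,\dots,\varphi_N$ and set
$$
\cM=\frac1N\sum_i\cM_{\varphi_i},\qquad \nu=\frac1N\sum_i\nu_{\varphi_i}.
$$

For $v\in\Lie J_\C$, the quadratic form $\varphi\mapsto\sum_r|\varphi^*\eta_r(v)|^2$ on $H$ has rank at most $2a$ and is bounded by $\|v\|^2|\varphi|^2$. Its trace is therefore at most $2a\|v\|^2$. This says that $a\Theta-\sum_i\varphi_i^*L$ is nef, and hence
\begin{equation}\label{equation: M2}
\cM^2\leq a^2\,\Theta_X^2/N^2.
\end{equation}

For a smooth real $2$-form $\rho$ on $X(\C)$ of total mass zero, define its energy by
$$
\cE(\rho)=\sup_f\Bigl(\int f\rho\Bigr)^2\Big/\int|df|^2,
$$
where $f$ runs over the nonconstant smooth real functions. Let $|\varphi|=1$, so that $\cM_\varphi-\cM$ has degree zero. By the Hodge index theorem of Faltings and Hriljac (see \cite{YZ17} for the adelic form), $-(\cM_\varphi-\cM)^2$ is the sum of a N\'eron--Tate height and of nonnegative local terms. The term at our complex embedding is a positive absolute constant times $\cE(\nu_\varphi-\nu)/d$. Since $\cM_\varphi^2\geq0$ and $\cM^2\geq0$, we get
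\begin{equation}\label{equation: Hodge}
\cM_\varphi\cdot\cM\gg\cE(\nu_\varphi-\nu)/d .
\end{equation}

\subsection{Concentrated curvature}
We write $\Ex$ for expectation.

\begin{lemma}\label{lemma: random map}
If $N^2/g$ is large in terms of $a$, there is a random unit vector $\varphi\in H$ such that $\Ex(\varphi\varphi^t)=\mathrm{Id}/N$ and $\Ex\,\cE(\nu_\varphi-\nu)\gg(N/g)^3$.
\end{lemma}

\begin{proof}
The $s\times N$ matrix of forms $(\varphi_i^*\eta_r)$ defines a holomorphic map $F\colon X(\C)\to\mathbb P^{sN-1}$ of degree at most $2g-2$. Represent $F(x)$ by a matrix $T_x$ of Hilbert--Schmidt norm $1$, and put $P_x=\operatorname{Re}(T_x^*T_x)$. This is a positive semidefinite operator on $H$, of trace $1$ and rank at most $2a$. By construction
$$
\nu_\varphi=N\langle P_x\varphi,\varphi\rangle\,\nu,\qquad\text{and so}\qquad\int P_x\,\nu=\mathrm{Id}/N .
$$
We use the Hilbert--Schmidt norm for operators. Then $P_x$ is a Lipschitz function of $F(x)$ for the Fubini--Study metric, with an absolute constant. The Dirichlet energy of $F$ is proportional to its degree, so
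\begin{equation}\label{equation: dP}
\int\|dP\|^2\ll g .
\end{equation}

By Lelong's inequality, a projective curve has area $\gg t^2$ in any ball of radius $t\leq1$ centered on it, uniformly in the ambient dimension. Hence $X(\C)$ can be partitioned into $O(g)$ measurable sets, on each of which $\|P_x-P_y\|\leq1/(4a)$. Since $1/(2a)\leq\|P_x\|^2\leq1$, we have $\Tr(P_xP_y)\geq1/(4a)$ when $x$ and $y$ lie in the same set. By the Cauchy--Schwarz inequality, the set of such pairs has $\nu\times\nu$-measure $\gg1/g$. Thus
\begin{equation}\label{equation: collision}
\iint\Tr(P_xP_y)^2\,\nu(x)\nu(y)\gg1/g .
\end{equation}

Choose $x$ with law $\nu$. Then choose $\varphi$ in an orthonormal eigenbasis of $P_x$, with probabilities given by the eigenvalues. We have $\Ex(\varphi\varphi^t\mid x)=P_x$, which gives the first assertion. Let $f_\varphi(y)=\langle P_y\varphi,\varphi\rangle$. Then $\int f_\varphi\,\nu=1/N$, while Jensen's inequality and \eqref{equation: collision} give
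$$
\Ex\int f_\varphi\,\nu_\varphi=N\,\Ex\int f_\varphi^2\,\nu\geq N\iint\Tr(P_xP_y)^2\,\nu(x)\nu(y)\gg N/g .
$$
If $N^2/g$ is large, it follows that $\Ex\int f_\varphi(\nu_\varphi-\nu)\gg N/g$. By \eqref{equation: dP},
$$
\Ex\int|df_\varphi|^2\leq\int\Ex\,|(dP)\varphi|^2=\frac1N\int\|dP\|^2\ll g/N .
$$
The definition of $\cE$ and the Cauchy--Schwarz inequality now yield $(N/g)^2\ll(g/N)\,\Ex\,\cE(\nu_\varphi-\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: lower}]
The statement is trivial if $N^2\ll g$. Otherwise, average \eqref{equation: Hodge} over the vector of Lemma \ref{lemma: random map}. Since $\Ex\,\cM_\varphi=\cM$, we find $\cM^2\gg N^3/(dg^3)$. Now apply \eqref{equation: M2} and \eqref{equation: Theta}.
\end{proof}

\section{An arithmetic form of Xiao's inequality}\label{section: slope}

Implied constants in this section are absolute. Our goal is the following inequality.

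\begin{proposition}\label{proposition: Xiao}
For every abelian subvariety $B\subseteq J$ of dimension $b$,
$$
h(B)-\tfrac12\log\chi(B)\leq\frac{6b}{g-1}\,h(J)+O(b\log g).
$$
\end{proposition}

The archimedean places require a lemma. For a compact Riemann surface $Y$ of genus $g\geq2$, let $\mu$ be the Arakelov probability measure and $G$ the Arakelov Green function.

\begin{lemma}\label{lemma: archimedean}
If $s$ is a holomorphic form on $Y$ of $L^2$-norm $1$, then
$$
(2g-2)\int\log\|s\|_\Ar\,\mu\leq\delta(Y)+O(g\log g).
$$
\end{lemma}

\begin{proof}
Write the Arakelov metric as $e^{2\psi}$ times the hyperbolic metric, and let $\mu_0$ be the hyperbolic probability measure. For a metric on $Y$, let $D=\log(\det'\Delta/\mathrm{area})$. One has $\delta(Y)=-6D_\Ar+O(g)$; see \cite{Sou89,JK09}. The curvature forms of the two metrics are $-4\pi(g-1)\mu$ and $-4\pi(g-1)\mu_0$, so Polyakov's formula reads
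$$
D_\Ar=D_\hyp+\frac{g-1}3\int\psi\,(\mu+\mu_0).
$$
Since $\log\|s\|_\Ar=\log\|s\|_\hyp-\psi$, the left-hand side in the lemma equals
\begin{equation}\label{equation: arch}
\delta(Y)+6D_\hyp+(2g-2)\Bigl(\int\log\|s\|_\hyp\,\mu+\int\psi\,\mu_0\Bigr)+O(g).
\end{equation}
Let $l$ be the minimum of $1$ and the length of a shortest closed geodesic. We bound the three unknown terms by means of $l$.

First, the mean value inequality on an embedded disc gives $\|s\|_\hyp\ll1/l$. This holds for every form of norm $1$, so $\mu$ is at most $O(l^{-2})$ times the hyperbolic area form.

Second, let $z$ be a Poincar\'e disc coordinate centered at a point $p$. On the disc $|z|\leq l/20$ write $\log G(x,y)=\log|z(x)-z(y)|+u(x,y)$, so that $\psi(p)=u(p,p)+O(1)$. Let $m$ be the uniform probability measure on the boundary circle. In each variable the Laplacian of $u$ is $-2\pi\mu$, and hence $u(p,p)=\iint u\,dm\,dm+O(1)$. The kernel $-\log G$ is positive semidefinite, so
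$$
\log(l/20)+\iint u\,dm\,dm=\iint\log G\,dm\,dm\leq0 .
$$
Therefore $\psi\leq\log(1/l)+O(1)$.

Third, the Selberg trace formula gives $\Tr e^{-t\Delta}=(g-1)I(t)+R(t)$ for the hyperbolic metric. Here $I$ is a universal function and $R$ is a sum of positive terms indexed by closed geodesics. Splitting the Mellin transform at $t=1$, we get
$$
\log{\det}'\Delta=O(g)-\int_0^1R(t)\frac{dt}t-\int_1^\infty(\Tr e^{-t\Delta}-1)\frac{dt}t .
$$
If $l<1$, a shortest geodesic contributes at least
$$
\frac{e^{-t/4}}{\sqrt{4\pi t}}\cdot\frac{l\,e^{-l^2/4t}}{2\sinh(l/2)}\gg\frac1l
$$
to $R(t)$ for $l^2/2\leq t\leq l^2$. In all cases, then, $D_\hyp\leq-c/l+O(g)$ for an absolute $c>0$.

Thus \eqref{equation: arch} is at most $\delta(Y)+4g\log(1/l)-6c/l+O(g)$. Maximizing over $l$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition: Xiao}]
We may assume $b>0$. Let $\pi\colon\mathcal X\to\operatorname{Spec}\mathcal O_K$ be a semistable minimal regular model of $X$, and give $\pi_*\omega_{\mathcal X}$ the $L^2$-metric. Let $\mathcal F$ be the saturated subbundle of rank $b$ formed by the differentials that come from $J/B^\perp$. It contains the pullbacks of the N\'eron differentials of $J/B^\perp$.

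If $s_1,\dots,s_b$ is an orthonormal basis of $\mathcal F$ at a complex place, the form $\prod_r\frac i2s_r\wedge\bar s_r$ has integral $\chi(B)$ over $B$. The isogeny $B\to J/B^\perp$ has degree $\chi(B)^2$, so the same form has integral $1/\chi(B)$ over $J/B^\perp$. Comparing the two metrics on $\det\mathcal F$ gives
$$
\widehat{\deg}\,\mathcal F\geq h(B)-\tfrac12\log\chi(B)-O(b).
$$
By the absolute Minkowski theorem (a consequence of \cite[Thm. 5.2]{Zha95a}), after enlarging $K$ there is a line subbundle $\mathcal N\subseteq\mathcal F$ with $\widehat{\deg}\,\mathcal N\geq\frac1b\widehat{\deg}\,\mathcal F-O(\log g)$.

The inclusion of $\mathcal N$ is a section of $\omega_{\mathcal X}\otimes\pi^*\mathcal N^{-1}$. Its divisor is effective, and so has nonnegative Arakelov intersection with $\omega_{\mathcal X}$ by \cite[Thm. 5]{Fal84}. If $s_\sigma$ is a unit vector of $\mathcal N_\sigma$, this means that
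$$
(2g-2)\,\widehat{\deg}\,\mathcal N\leq\omega^2+\frac{2g-2}{[K:\Q]}\sum_\sigma\int\log\|s_\sigma\|_\Ar\,\mu_\sigma .
$$
By Lemma \ref{lemma: archimedean} and \eqref{equation: Noether}, the right-hand side is at most $12h(J)+O(g\log g)$. The proposition follows.
\end{proof}

Taking $B=W^\perp$ and using \eqref{equation: heights}, we obtain for every abelian subvariety $W\subseteq J$
\begin{equation}\label{equation: Xiao}
\Bigl(1-\frac{6(g-\dim W)}{g-1}\Bigr)h(J)\leq h(W)+\tfrac32\log\chi(W)+O(g\log g).
\end{equation}

\section{Abelian varieties with many short periods}\label{section: periods}

Let $(Q,L)$ be a polarized abelian variety of dimension $u\geq1$ over $k\subset\C$, and set
$$
N=\chi(Q)^{1/u},\qquad\lambda=\max\{1,\,h(Q),\,\log\chi(Q),\,\log d\}.
$$
Implied constants in this section are absolute. We will use three known results.
\begin{enumerate}[a)]
\item Every nonzero period $\varpi$ of $Q$ satisfies $\|\varpi\|^{-2}\leq d\,(2u)^{O(1)}\lambda$. This is the matrix lemma \cite[Thm. 1.1]{GR14a}.
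\item Give the cotangent space of $Q$ its N\'eron lattice over a field of semistable reduction and the metrics dual to those defined by $L$. Every line in its $t$-th symmetric power has arithmetic degree at most $t\,(2u)^{O(1)}\lambda$. See \cite{Gra01} and \cite[\S3]{GR14a}.
\item If a nonzero section of an ample line bundle $M$ on $Q$ vanishes to order greater than $ut$ at $0$, for an integer $t\geq1$, then $t^{\operatorname{codim}B}\deg_MB\leq\deg_MQ$ for some abelian subvariety $B\subsetneq Q_\Qbar$. This is a special case of Nakamaye's multiplicity estimate \cite{Nak07}.
\end{enumerate}

\begin{proposition}\label{proposition: periods}
Suppose that $\chi(B)\geq N^{\dim B}$ for every abelian subvariety $B\subseteq Q_\Qbar$. Suppose also that $Q$ has $r\geq1$ periods of norm at most $\rho$ that are linearly independent over $\Z$, where $\rho\geq1$. Then
$$
N\leq(2u)^{O(u/r)}\,d\,\lambda^3\rho^2 .
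$$
\end{proposition}

\begin{proof}
We may assume that $\rho^2\leq N$, so that $\log\rho\leq\lambda$. Let $w=\lceil r/2\rceil$.

\emph{Coordinates.} By a) and Minkowski's theorem, the lattice spanned by the $r$ periods has covolume at least $\exp(-(2u)^{O(1)}\lambda)$. Hence, given a real subspace of dimension less than $r$, one of these periods lies at distance at least $\exp(-(2u)^{O(1)}\lambda)$ from it. As $2(w-1)<r$, we can select $\varpi_1,\dots,\varpi_w$ among them, each at such a distance from the complex span of the previous ones. Put $e_i=\varpi_i/\rho$ for $i\leq w$, and complete these vectors by an orthonormal basis of their orthogonal complement in $\Lie Q_\C$. The $e_i$ have norm at most $1$, and the dual coordinates $z_1,\dots,z_u$ have norm at most $\exp((2u)^{O(1)}\lambda)$.

\emph{Parameters.} Let $K/k$ be a finite extension over which $Q$ is semistable and $L$ is represented by a symmetric rigidified line bundle, which we equip with its canonical metrics. Let $\Sigma$ be the set of the $[K:\Q]/d$ embeddings of $K$ that extend $k\subset\C$. For a large absolute constant $c$ and an integer $n\to\infty$, put
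$$
\Lambda=d\,(2u)^c\lambda,\qquad\gamma=\bigl(10\,(3u^2)^u\Lambda/d\bigr)^{1/w},\qquad T=\lceil2u^2Nn\rceil,\qquad\tau=\lceil T/\gamma\rceil .
$$
Our hypothesis gives $\deg_{L^n}Q/\deg_{L^n}B\leq(uNn)^{\operatorname{codim}B}$ for all $B$. By c), a nonzero section of $L^n$ therefore vanishes to order at most $T$ at $0$. Let $\cI$ be the set of multi-indices $\alpha\in\Z_{\geq0}^u$ such that $|\alpha|\leq T$ and $\alpha_i<\tau$ for all $i\leq w$. Since $h^0(L^n)=(Nn)^u$, for large $n$ we have
\begin{equation}\label{equation: count}
\#\cI\leq\tau^w(T+1)^{u-w}\leq\frac{d}{10\Lambda}\,h^0(L^n).
\end{equation}

\emph{The auxiliary section.} Consider the sections of $L^n$ over $K$ with supremum norm at most $1$ at the finite places and at most $e^T$ at the infinite places. The canonical height of $Q$ is zero. By the arithmetic Hilbert--Samuel formula \cite{Zha95b} and Minkowski's theorem, the number of these sections is at least $\exp((1-o(1))[K:\Q]\,T\,h^0(L^n))$.

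At an embedding $\sigma$, a section $s$ is given by an entire function $\theta_\sigma$ with $\|s\|(z)=|\theta_\sigma(z)|e^{-\pi n\|z\|^2/2}$. For $\sigma\in\Sigma$, Cauchy's inequality on the unit polydisc bounds the Taylor coefficients $c_{\sigma,\alpha}$ of $\theta_\sigma$ at $0$ by $e^{2T}$. A disc of radius $e^{2T}$ can be cut into at most $e^{8\Lambda T}$ pieces of diameter at most $e^{-\Lambda T}$. By \eqref{equation: count}, the families $(c_{\sigma,\alpha})_{\sigma\in\Sigma,\alpha\in\cI}$ thus fall into at most $\exp(\frac45[K:\Q]\,T\,h^0(L^n))$ boxes. The difference of two sections in the same box is a section $s\neq0$, of norm at most $1$ at the finite places and $2e^T$ at the infinite places, such that
\begin{equation}\label{equation: small}
|c_{\sigma,\alpha}|\leq e^{-\Lambda T}\qquad(\sigma\in\Sigma,\ \alpha\in\cI).
\end{equation}

\emph{A large coefficient.} Let $t\leq T$ be the order of $s$ at $0$, and let $\xi$ be its leading term, an element of the $t$-th symmetric power of the cotangent space. It is integral, because $s$ extends to the identity component of the N\'eron model. By b),
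$$
\sum_{\sigma\colon K\to\C}\log\|\xi\|_\sigma\geq-[K:\Q]\,T\,(2u)^{O(1)}\lambda .
$$
Cauchy's inequality in orthonormal coordinates bounds each summand above by $(2u)^{O(1)}T$. Hence $\log\|\xi\|_\sigma\geq-dT(2u)^{O(1)}\lambda$ for some $\sigma\in\Sigma$. Given the bound on the norms of the $z_i$, if $c$ is large enough there is an $\alpha$ with $|\alpha|=t$ and
\begin{equation}\label{equation: large}
|c_{\sigma,\alpha}|>e^{-\Lambda T}.
\end{equation}
By \eqref{equation: small} we have $\alpha\notin\cI$, so $\alpha_i\geq\tau$ for some $i\leq w$.

\emph{Extrapolation.} Let $f(z_i)$ be the coefficient of $\prod_{l\neq i}z_l^{\alpha_l}$ in $\theta_\sigma$. Since $\theta_\sigma$ vanishes to order $t$ at every period, $f$ vanishes to order at least $\alpha_i$ on $\rho\Z$, and its leading coefficient at $0$ is $c_{\sigma,\alpha}$. Cauchy's inequality gives
$$
|f(z)|\leq2\exp\bigl(T+\pi n(|z|+u)^2/2\bigr)\leq\exp(4T+\pi n|z|^2).
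$$
Let $m=\lceil5\Lambda\gamma\rceil$. We apply Jensen's formula on the circle of radius $e\rho m\geq1$, keeping the zeros $\pm\rho,\dots,\pm m\rho$. Together with \eqref{equation: large} it yields
$$
-\Lambda T<4T+24\,n\rho^2m^2-2m\tau .
$$
As $m\tau\geq(\Lambda+4)T$, we deduce that $\tau\leq24\,n\rho^2m$. Therefore $Nn\leq T\leq\gamma\tau\ll n\rho^2\Lambda\gamma^2$. Since $\gamma\leq(2u)^{O(u/r)}\lambda$ and $r\leq2u$, this is the desired bound.
\end{proof}

\section{The upper bound}\label{section: proofs}

In this section, homomorphisms, abelian subvarieties and simple factors are taken over $k$ unless stated otherwise. We put
$$
\cL=\log\bigl(g\,d\,(h(J)+2)\bigr).
$$

\subsection{Isogeny estimates}
We need the following consequences of the explicit results of Gaudron and R\'emond \cite{GR14b,GR23}. Let $S/k$ be an abelian variety of dimension $s$.
\begin{enumerate}
\item[(I1)] There is an isogeny from $S$ to a product of simple abelian varieties whose degree has logarithm at most $(2s)^{O(1)}\log(d(h(S)+2))$. The logarithm of the discriminant of $\End(S)$ satisfies the same bound.
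\item[(I2)] Consider the abelian varieties isogenous to abelian subvarieties of powers of $S$. Any two isogenous ones are related by an isogeny whose kernel is killed by an integer $e\geq 1$ with $\log e\ll_s\log(d(h(S)+2))$.
\end{enumerate}

\begin{lemma}\label{lemma: Apart}
Let $V\subseteq J$ be an abelian subvariety and let $W$ be its $A$-part. Suppose that the dimensions of the pairwise nonisogenous simple factors of $V$ add up to at most $s$. Then
$$
h(W)\ll_a g\,(h(A)+\log2d),\qquad\log\chi(W)\leq\log\chi(V)+O_s(g\cL).
$$
\end{lemma}

\begin{proof}
By (I1), the simple factors of $A$ have representatives of height $\ll_ah(A)+\log2d$. By (I2) with $S=A$, the variety $W$ is related to a product of these by an isogeny whose degree has logarithm $\ll_ag\log(d(h(A)+2))$. This gives the first bound.

By (I1) applied to $J$, the distinct simple factors of $V$ have representatives whose product $S$ satisfies $\log(h(S)+2)\ll\cL$. Let $W'$ be the complement of $W$ in $V$. By (I2) there is an isogeny $f\colon W\times W'\to V$ whose kernel is killed by $e$, with $\log e\ll_s\cL$. As $\Hom(W,W')=0$, it maps $W$ onto $W$ and $W'$ onto $W'$. A point of $W\cap W'$ can thus be written as $f(y,0)=f(0,y')$, and then $ey=0$. Hence $\#(W\cap W')\leq e^{2g}$, and we conclude by \eqref{equation: chi}.
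\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: upper} $i)$]
Apply Lemma \ref{lemma: Apart} with $V=J$ and $s=g$. Since $\dim W>(5g+1)/6$, the coefficient of $h(J)$ in \eqref{equation: Xiao} is at least $1/(g-1)$. We obtain $h(J)\ll_{a,g}h(A)+\log2d+\log(h(J)+2)$, and the last term can be absorbed in the left-hand side.
\end{proof}

\subsection{Random periods}
From now on, implied constants depend on $a$ and $\varepsilon$, and $g$ is large in terms of them. We may assume $\varepsilon\leq1/6$. Put
$$
\eta=\varepsilon/(20a^2),\qquad m=\lceil\eta g\rceil,\qquad j=4m+2\leq5\eta g .
$$
Call a simple factor of $J$ \emph{rare} if its multiplicity in $J$ is at most $m$ and it is not a factor of $A$. Call it \emph{frequent} otherwise. The dimensions of the distinct frequent factors add up to at most $a+1/\eta$. Let $\Omega$ be the period lattice of $J$.

\begin{lemma}\label{lemma: generic}
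There are $\varpi_1,\dots,\varpi_j\in\Omega$ of norm at most $e^{O(\cL)}$ with the following property. If $Q=J/B$ has dimension $u\geq1$ and only rare factors, then the images of the $\varpi_i$ in $H_1(Q_\C,\Z)$ span a group of rank greater than $\min(u,m)$.
\end{lemma}

\begin{proof}
Let $R=\End(J)$. By (I1) there is a prime $\ell>2g$ with $\log\ell\ll\cL$ that does not divide the discriminant of $R$. Then $R/\ell R$ is semisimple, and every $R\otimes\Z_\ell$-lattice is projective.

We first count the subspaces of $\Omega/\ell\Omega$ that arise from the subvarieties $B$ in the statement, for given $u$. Let $I=\{\varphi\in R:\varphi(J)\subseteq B\}$. This is a saturated right ideal, so $I\otimes\Z_\ell$ is generated by an idempotent. It follows that $H_1(B_\C,\F_\ell)=I\cdot(\Omega/\ell\Omega)$, which depends only on $I/\ell I$.

We have $(R/I)\otimes\Q=\Hom(J,Q)\otimes\Q$. This space has dimension at most $2mu$, because the factors of $Q$ are rare and $\operatorname{rank}\End(S)\leq2\dim S$ for simple $S$. The isogeny class of $Q$ determines the semisimple module $R/(I+\ell R)$ up to isomorphism, and $I/\ell I$ is the annihilator of one of its at most $\ell^{2mu}$ elements. There are at most $(g+1)^u$ possible isogeny classes. Hence there are at most $(g+1)^u\ell^{2mu}$ subspaces.

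Now choose $j$ elements of $\Omega/\ell\Omega$ uniformly and independently. For a given $B$, their images in $H_1(Q_\C,\F_\ell)\simeq\F_\ell^{2u}$ lie in some subspace of dimension $\min(u,m)$ with probability at most $\ell^{2um}\ell^{-ju}$. The probability that this happens for some $B$ is at most
$$
\sum_{u\geq1}(g+1)^u\ell^{(4m-j)u}=\sum_{u\geq1}\Bigl(\frac{g+1}{\ell^2}\Bigr)^u<1 .
$$
Any lifts to $\Omega$ of a successful choice have the required rank property.

It remains to find short lifts. By a) of \S\ref{section: periods}, the minimum of $\Omega$ is at least $e^{-O(\cL)}$. The polarization is principal, so $\Omega$ is isometric to its dual. By the transference theorem \cite{Ban93}, $\Omega$ has a basis of vectors of norm at most $e^{O(\cL)}$. We take lifts whose coordinates in this basis lie between $0$ and $\ell$.
\end{proof}

Fix such periods, and let $U\subseteq J$ be the smallest abelian subvariety (over $k$) whose period lattice contains them.

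\begin{lemma}\label{lemma: quotients}
The variety $U^\perp$ has only frequent factors, and the $A$-part of $U$ has dimension at most $\varepsilon g/2$. If $U\to Q$ is surjective and the images of the $\varpi_i$ span a group of rank $r$, then $\dim Q\ll r$.
\end{lemma}

\begin{proof}
Let $J_0\subseteq J$ be the largest abelian subvariety with only frequent factors. The $\varpi_i$ vanish in $J/(U+J_0)$, so $U+J_0=J$ by Lemma \ref{lemma: generic}. This proves the first assertion.

Let $S$ be simple. By the minimality of $U$, a homomorphism $Q\to S$ that kills the images of the $\varpi_i$ is zero. Thus $\Hom(Q,S)$ embeds in $H_1(S_\C,\Z)^r$, and the $S$-part of $Q$ has dimension at most $2r(\dim S)^2$. For $Q=U$ this bounds the dimension of the $A$-part by $2ja^2\leq\varepsilon g/2$. For general $Q$ it shows that the frequent factors contribute $O(r)$ to $\dim Q$.

Let $Q'$ be the quotient of $Q$ by its frequent factors. Up to isogeny, $U\to Q'$ factors through the surjection $U\to J/J_0$. Lemma \ref{lemma: generic} then gives $r\geq\min(\dim Q',m)\geq\eta\dim Q'$.
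\end{proof}

\begin{proposition}\label{proposition: degree}
We have $\log\chi(U)\ll g\cL$.
\end{proposition}

\begin{proof}
We may assume $U\neq0$. Let $N_0$ be the maximum of
$$
\bigl(\chi(U)/\chi(B)\bigr)^{1/(\dim U-\dim B)}
$$
over the abelian subvarieties $B\subsetneq U_\Qbar$. Taking $B=0$ shows that $N_0\geq1$ and $\log\chi(U)\leq g\log N_0$.

The function $B\mapsto\log\chi(B)-\dim B\cdot\log N_0$ attains its minimum at $U$ and at some proper subvariety. Logarithms of covolumes are submodular, so the identity component of the intersection of two minimizers is again a minimizer. Hence there is a smallest minimizer $B_0\neq U$. Being unique, it is defined over $k$. Note that $\chi(B_0)\leq\chi(U)$.

Let $Q=U/B_0$, and let $B_0'$ be the complement of $B_0$ in $U$. By \eqref{equation: chi}, the isogeny $B_0'\to Q$ has degree $e\leq\chi(U)^2$, and $\chi(B_0')\leq\chi(U)^3$. Polarize $Q$ by pulling back along the isogeny $Q\to B_0'$ whose composition with $B_0'\to Q$ is multiplication by $e$. The associated norm on $\Lie Q_\C$ is $e$ times the quotient norm. Therefore, for $B_0\subseteq B\subseteq U_\Qbar$,
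$$
\chi(B/B_0)=e^{2\dim(B/B_0)}\chi(B)/\chi(B_0)\geq(e^2N_0)^{\dim(B/B_0)},
$$
with equality for $B=U$.

Proposition \ref{proposition: periods} thus applies to $Q$, with $N=e^2N_0$ and $\rho=e\cdot\exp(O(\cL))$. By Lemma \ref{lemma: quotients} we can take $r\gg\dim Q$. By \eqref{equation: heights}, $h(Q)\leq h(J)+O(\log\chi(U))$, so that $\log\lambda\ll\cL+\log(1+\log\chi(U))$. The factor $e^2$ cancels, and we obtain
$$
\log\chi(U)\leq g\log N_0\ll g\cL+g\log(1+\log\chi(U)).
$$
Since $\cL\geq\log g$, this implies the proposition.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{theorem: upper} $ii)$]
Let $V=U^\perp$ and let $W$ be its $A$-part. By Lemma \ref{lemma: quotients},
$$
\dim W\geq q_A(X)-\varepsilon g/2\geq(5/6+\varepsilon/2)\,g .
$$
For large $g$, the coefficient of $h(J)$ in \eqref{equation: Xiao} is therefore at least $\varepsilon$. All factors of $V$ are frequent, so Lemma \ref{lemma: Apart} applies with $s=a+1/\eta$. As $\chi(V)=\chi(U)$, that lemma and Proposition \ref{proposition: degree} give $h(W)+\log\chi(W)\ll g(h(A)+\cL)$. By \eqref{equation: Xiao},
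$$
h(J)\ll g\bigl(h(A)+\log gd+\log(h(J)+2)\bigr).
$$
Writing $\log(h(J)+2)\leq\log g+\log(h(J)/g+1)$, we can absorb the last term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: main}]
Suppose that $q_A(X)\geq(5/6+\varepsilon)g$, with $g$ large in terms of $a$ and $\varepsilon$. Some simple factor of $A$ has multiplicity at least $5g/(6a)$ in $J$. Theorems \ref{theorem: lower} and \ref{theorem: upper} give
$$
g^2/d\ll h(J)+g\ll g\,\bigl(h(A)+\log gd\bigr).
$$
Hence $g/d\ll h(A)+\log(g/d)+2\log d$, and so $g\ll d\,(h(A)+\log2d)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary: CM}]
Orr and Skorobogatov \cite{OS18} proved that the geometrically CM abelian varieties of bounded dimension over fields of bounded degree form finitely many $\Qbar$-isomorphism classes. In particular, their heights are bounded.

For $i)$, let $A$ be the largest CM abelian subvariety of $J_\Qbar$, which is defined over $k$. Theorem \ref{theorem: upper} $i)$ bounds $h(J)$ in terms of $g$ and $d$. The Northcott property of the Faltings height on the moduli space of principally polarized abelian varieties and Torelli's theorem then give the finiteness. For $ii)$, Theorem \ref{theorem: main} bounds $g$, and $i)$ applies in each remaining genus.
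\end{proof}

\end{document}
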